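\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Pp}{\mathcal P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On the Limiting Shape of Collisions\\ in the $N$-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ gravitating point masses in $\R^d$, some or all of which collide at a given instant. We prove that the rescaled configuration of each colliding group converges to a single central configuration, along a curve of finite length. No isolation or non-degeneracy assumption is made. This settles the problem of infinite spin, and that of the limiting shape, for every $N$, every dimension and all masses. The result holds for the logarithmic potential and for every potential $r^{-\alpha}$ with $\alpha>0$, except $\alpha=2$, where it fails. We obtain the same conclusion for parabolic escapes, and we compute the Hausdorff dimension of the set of initial data leading to each type of collision.
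\end{abstract}

\section{Introduction}

Collisions of gravitating point masses have been investigated for well over a century, beginning with the work of Painlev\'e \cite{Pa}, Sundman \cite{Su} and Chazy \cite{Ch}, followed by that of Wintner \cite{Wi} and Siegel \cite{Si}.

The basic feature of a collision is that it is nearly self-similar. If $t$ is the time left before the impact, the colliding group has size of order $t^{2/3}$, and its configuration, magnified to unit size, approaches the \emph{set} of central configurations; see \cite{Wi} for total collisions and \cite{Sp} for partial ones. The classical question, discussed by Chazy and Wintner, is whether it approaches a \emph{point} of this set. There are two ways in which this could fail. Since a rotated central configuration is again central, the group might keep turning as it shrinks. This is called \emph{infinite spin}. The shape itself might also wander along a continuum of non-congruent central configurations. To exclude such continua is, in the plane, the sixth problem of Smale. It has been solved for four bodies \cite{HM} and for five bodies with generic masses \cite{AK}, but not in general.

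Convergence is known for three bodies \cite{Si} and under non-degeneracy assumptions \cite{Ch,El}. However, degenerate central configurations do exist \cite{Pal}. Arguments intended to cover them were proposed in \cite{SH,Sa2}. As explained in \cite{MM}, they are not conclusive, because a system that changes its shape can turn while its angular momentum vanishes.

A major advance is due to Moeckel and Montgomery \cite{MM}. They excluded infinite spin for total collisions in the plane, provided the limiting central configuration is \emph{isolated} up to rotations. Their theorem has been extended to planar partial collisions \cite{GSZ}, to planar parabolic motions \cite{WY} and, with restrictions on the limiting configuration, to total collisions in higher dimension \cite{PZ,YZ}. To our knowledge, isolation is assumed in all these works.

Our aim is to answer the question with no hypothesis on the central configurations. We show that every collision (total, partial, or of several groups at once), in every dimension, has a limiting configuration, and that the line joining any two colliding bodies turns through a finite total angle; see Theorem \ref{main}.

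Our argument resembles in outline the scheme by which Galdi, M\'acha and Ne\v casov\'a \cite{GMN} determined the terminal motion of a rigid body containing a viscous gas. There, the energy balance forces the relative velocity to vanish on the $\Omega$-limit set. By invariance, this set consists of steady states in which pressure balances centrifugal force. One then shows that it contains a single point. The $N$-body problem has no viscosity, but in self-similar variables it acquires both a friction term and a term of centrifugal type; see \eqref{resc}. Its steady states are the central configurations, and the first two steps have counterparts here, although the friction may have the ``wrong'' sign.

The third step needs a different tool. In \cite{GMN} the steady states are shown to be isolated, which here is precisely the property we lack. We use the gradient inequality of \L ojasiewicz \cite{Lo}. This inequality is also used in \cite{MM}, on a center manifold, which need not be analytic. We apply it to the full second order equation, whose potential is analytic, and we do not factor out rotations. The Lyapunov function is adapted from Haraux and Jendoubi \cite{HJ} and, for the forcing term, from \cite{CJ}. That the sign of the friction is immaterial is familiar from Simon's work on tangent cones \cite{Sim}. Once the problem is viewed in this way, the Newtonian case has a short proof.

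The same method gives considerably more. First, we establish the necessary a priori bounds for potentials $r^{-\alpha}$ with any $\alpha>0$, $\alpha\ne2$, allowing also repulsive pairs, and for the logarithmic potential. For attractive forces with $0<\alpha<2$ these bounds are known \cite{Sp,FT}; for earlier estimates in the logarithmic case see \cite{BFT}. It follows that, among attractive power laws, infinite spin occurs \emph{only} for $\alpha=2$. Second, we prove convergence for parabolic escapes, where the escaping objects may themselves be binaries or larger clusters; see Theorem \ref{escape}. Third, we sharpen the theorem of Saari \cite{Sa} (see also \cite{FK}) that collisions have measure zero. For $d\ge2$, the data for which $N$ gravitating bodies end at exactly $k<N$ distinct points form a set of Hausdorff codimension $d(N-k)-1$; see Theorem \ref{dimension}. Dimension counts of this kind go back to \cite{Si,SH,Sa2}. Theorem \ref{main} is what allows us to carry one out without information on the central configurations. We make no claim about Smale's problem itself, or about non-collision singularities.

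In Section \ref{form} we introduce the equations and their rescaled form, and in Section \ref{steady} we discuss the steady states. Section \ref{est} contains the a priori bounds. The $\Omega$-limit set is analyzed in Section \ref{long}, where Theorems \ref{main} and \ref{escape} are proved. Section \ref{size} deals with the dimension of the collision set.

\section{Formulation of the Problem and Rescaled Equations}\label{form}

Let $x=(x_1,\dots,x_N)\in\R^{dN}$, $d\ge1$, be the positions of masses $m_i>0$, and let $r_{ij}=|x_i-x_j|$. We use the scalar product $\ip{x}{\tilde x}=\sum m_i\,x_i\cdot\tilde x_i$, with norm $\|\cdot\|$ and gradient $\nabla$. The equations of motion are
\begin{equation}\label{newton}
\ddot x=\nabla U(x),\qquad
U=\sum_{i<j}c_{ij}\,r_{ij}^{-\alpha}\ \ (\alpha>0),\qquad
U=-\sum_{i<j}c_{ij}\log r_{ij}\ \ (\alpha=0),
\end{equation}
with real constants $c_{ij}$. We speak of the \emph{gravitational case} if $c_{ij}=m_im_j$. Newton's law is the gravitational case with $\alpha=1$. For $S\subset\{1,\dots,N\}$, let $U_S$ be the potential of the bodies in $S$ alone. We always assume the following.
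\begin{itemize}
\item[(H)] If $\alpha>0$, no $U_S$ with $|S|\ge2$ has a critical point. If $\alpha=0$, all $c_{ij}$ are positive.
\end{itemize}

\begin{rem}
Condition (H) holds whenever all $c_{ij}>0$, since $\ip{\nabla U_S}{x}=-\alpha U_S<0$ for $\alpha>0$. In particular, it is no restriction in the gravitational case. For charged bodies, $c_{ij}=Gm_im_j-q_iq_j$ and $\alpha>0$, it holds for almost every $G$. Indeed, write $U_S=GA-B$. At a critical point $U_S=0$, so $G$ is a critical value of $B/A$, and Sard's theorem applies.
\end{rem}

Since \eqref{newton} is reversible, we may take as independent variable the time left before the impact.

\begin{Def}
A \emph{collision solution} is a solution of \eqref{newton} on an interval $(0,t_0]$ that tends, as $t\downarrow0$, to a configuration $x_*$ in which at least two bodies coincide. Its \emph{type} is the partition $\Pp$ of $\{1,\dots,N\}$ into blocks of bodies with the same limit position. The number of blocks is denoted by $k$.
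\end{Def}

Let $\Delta$ be the space of configurations that are constant on each block. Let $Y=\Delta^\perp$, and let $\Pi$ be the orthogonal projection onto $Y$. Then $\dim\Delta=dk$ and $\dim Y=d(N-k)$. We write $x=z+\xi$ with $\xi=\Pi x$. Thus $z$ lists the centers of mass of the blocks, and $\xi$ the positions relative to them.

Split $U=U_0+U_1$, where $U_0$ contains the pairs belonging to the same block. Then $U_0(x)=U_0(\xi)$, $\nabla U_0\in Y$, and $U_1$ is analytic near $x_*$. Hence
\begin{equation}\label{split}
\ddot\xi=\nabla U_0(\xi)+f,\qquad f:=\Pi\nabla U_1(x),\qquad \ddot z=(1-\Pi)\nabla U_1(x),
\end{equation}
where $f$ and $\ddot z$ are bounded. In particular, $\dot z$ has a limit at $t=0$, and $z=x_*+O(t)$.

We now set $\xi(t)=\rho\,y(\tau)$ and denote $d/d\tau$ by a prime. For $\alpha>0$ we make the classical choice \cite{Wi}
\begin{equation}\label{var1}
\beta=\frac2{2+\alpha},\qquad \rho=t^\beta,\qquad \tau=-\log t,\qquad\text{so that}\quad \dot\xi=t^{\beta-1}(\beta y-y').
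\end{equation}
For $\alpha=0$ we define $\tau$ and $\rho$ by
\begin{equation}\label{var2}
t=\int_\tau^\infty e^{-s^2/2}\,ds,\qquad \rho=e^{-\tau^2/2},\qquad\text{so that}\quad \dot\rho=\tau,\quad \dot\xi=\tau y-y'.
\end{equation}
In this case $t\le\rho/\tau$, and $\rho\sim t\sqrt{2|\log t|}$ as $t\downarrow0$. After decreasing $t_0$, in both cases $\tau$ ranges over an interval $[\tau_0,\infty)$ with $\tau_0\ge1$. One more differentiation turns \eqref{split}$_1$ into
\begin{equation}\label{resc}
y''=\Gamma y'+\nabla W(y)+g,\qquad W(y):=U_0(y)+\frac\lambda2\|y\|^2,
\end{equation}
where
\begin{equation}\label{coef}
\begin{array}{llll}
\Gamma=\kappa:=2\beta-1,\quad&\lambda=\beta(1-\beta),\quad&g=t^{2-\beta}f\quad&\text{if }\alpha>0,\\[2pt]
\Gamma=\tau,&\lambda=1,&g=\rho f&\text{if }\alpha=0.
\end{array}
\end{equation}
Note that $\|g\|\le Ce^{-\tau}$, and that $\kappa=(2-\alpha)/(2+\alpha)$ vanishes only for $\alpha=2$. The energy balance for \eqref{resc} reads
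\begin{equation}\label{energy}
E'=\Gamma\|y'\|^2+\ip g{y'},\qquad E:=\tfrac12\|y'\|^2-W(y).
\end{equation}

As for notation, $\delta(y)$ is the least distance $|y_i-y_j|$ between two bodies of the same block, and $\Oo=\{y\in Y:\delta(y)>0\}$. The letters $c,C$ stand for positive constants that may depend on the solution and may change from line to line.

\section{Steady-State Solutions}\label{steady}

The steady states of \eqref{resc} with $g=0$ are the points $a\in\Oo$ such that
\begin{equation}\label{cc}
\nabla U_0(a)+\lambda a=0 .
\end{equation}
Equivalently, each block of $a$ with at least two bodies is a \emph{central configuration} with multiplier $\lambda$. All we shall need to know about the structure of this set comes from the analyticity of $W$ on $\Oo$, through the following classical result \cite{Lo}.

\begin{lemm}[\L ojasiewicz]\label{loj}
Let $W$ be real analytic near a point $a$ of a Euclidean space. For every sufficiently small $\theta>0$ there is a neighborhood of $a$ in which
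\[
|W(y)-W(a)|^{1-\theta}\le C\|\nabla W(y)\| .
\]
\end{lemm}

The next lemma shows that, under (H), the forces between very close bodies cannot cancel.

\begin{lemm}\label{force}
If $\alpha>0$, there is $c_0>0$ such that $\|\nabla U_0(y)\|\ge c_0\,\delta(y)^{-\alpha-1}$ for all $y\in\Oo$.
\end{lemm}

\begin{proof}
Otherwise, by homogeneity, there are $y^n$ with $\delta(y^n)=1$ and $\nabla U_0(y^n)\to0$. Along a subsequence, a fixed pair $(i,j)$ realizes $\delta(y^n)$, and all distances in its block converge in $[1,\infty]$. Let $S$ consist of the bodies of this block that stay at bounded distance from the body $i$. Then $|S|\ge2$. Along a further subsequence, the points $y^n_l-y^n_i$, $l\in S$, have distinct limits. The forces exerted on them by the rest of the block tend to zero. The limit is thus a critical point of $U_S$, contrary to (H).
\end{proof}

\begin{rem}\label{cotes}
If $\alpha=2$ there is no friction, and steady states do not govern the collision. Let $c_{ij}>0$, $d\ge2$ and $\omega\neq0$. Let $b\in\mathbb C^N$ minimize $U+\frac12(\frac14+\omega^2)\|\cdot\|^2$ among planar configurations. Then $x(t)=t^{1/2}e^{i\omega\log t}\,b$ solves \eqref{newton}. This well-known spiral is a total collision with infinite spin.
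\end{rem}

\section{Uniform estimates for collision solutions}\label{est}

In this section we show that the rescaled trajectory is relatively compact.

\begin{prop}\label{compact}
Let $\alpha\ge0$, $\alpha\ne2$. For every collision solution, $y(\tau)$ remains in a compact subset of $\Oo$ and $y'(\tau)$ is bounded.
\end{prop}

The proof is divided into three cases. The first two start from the following estimate, which follows the classical argument of Sundman and Sperling. Put
\[
I=\|\xi\|^2,\qquad h_0=\tfrac12\|\dot\xi\|^2-U_0(\xi).
\]

\begin{lemm}\label{sund}
If $0\le\alpha<2$, then $\int_0^{t_0}\|\dot\xi\|^2dt<\infty$, $h_0$ is bounded, and $I\le Ct$.
\end{lemm}

\begin{proof}
Let $J(t)=\int_t^{t_0}\|\dot\xi\|^2$. Since $\dot h_0=\ip f{\dot\xi}$, we have $|h_0|\le C(1+J(t)^{1/2})$ on $[t,t_0]$. The quantity $\ip{\nabla U_0(\xi)}\xi$ equals $-\alpha U_0(\xi)$ if $\alpha>0$, and is constant if $\alpha=0$. In both cases
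\[
\ddot I=(2-\alpha)\|\dot\xi\|^2+2\alpha h_0+O(1),
\]
and therefore
\[
\dot I(t)=-(2-\alpha)J(t)+O\big(1+J(t)^{1/2}\big).
\]
If $J$ were unbounded, $\dot I$ would be negative near $t=0$. This is impossible, because $I>0$ and $I(0+)=0$. Hence $J$, $h_0$ and $\dot I$ are bounded.
\end{proof}

\subsection{The case $0<\alpha<2$}

Here $\kappa>0$, and \eqref{energy} gives
\begin{equation}\label{Eup}
E'\ge\tfrac\kappa2\|y'\|^2-C\|g\|^2 .
\end{equation}
Thus $E$ has a limit in $(-\infty,+\infty]$. Let $R=\|y\|^2$. By \eqref{var1},
\[
t^{2-2\beta}h_0=\tfrac12\|\beta y-y'\|^2-U_0(y)=E+\tfrac\beta2(R-R').
\]
Since $\beta<1$, Lemma \ref{sund} yields
\begin{equation}\label{R}
\tfrac\beta2\,(e^{-\tau}R)'=e^{-\tau}\big(E+o(1)\big),\qquad 0<e^{-\tau}R=t^{1-2\beta}I\to0 .
\end{equation}
A positive function tending to zero cannot be eventually increasing, so the limit of $E$ is finite. Integrating \eqref{R} over $(\tau,\infty)$, we find that $R$ is bounded. So is $\delta(y)$. From \eqref{Eup} and $\|y'\|^2=2E+2W$ we then get
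\begin{equation}\label{two}
\int_{\tau_0}^\infty\|y'\|^2<\infty,\qquad \|y'\|\le C\delta(y)^{-\alpha/2}.
\end{equation}

It remains to bound $\delta(y)$ from below. Fix $\tau_1$, put $\delta_1=\delta(y(\tau_1))$, and consider the interval $[\tau_1,\tau_1+\ell]$ with $\ell=\eta\,\delta_1^{1+\alpha/2}$. If $\eta>0$ is small, independently of $\tau_1$, then \eqref{two}$_2$ and a continuity argument show that on this interval
\[
\|y-y(\tau_1)\|\le C\eta\delta_1,\qquad \tfrac12\delta_1\le\delta(y)\le2\delta_1,\qquad
\|\nabla U_0(y)-\nabla U_0(y(\tau_1))\|\le C\eta\delta_1^{-\alpha-1}.
\]
Let $e$ be the unit vector in the direction of $\nabla U_0(y(\tau_1))$. By \eqref{resc} and Lemma \ref{force},
\[
\ip{y''}e\ge(c_0-C\eta)\delta_1^{-\alpha-1}-C\big(1+\delta_1^{-\alpha/2}\big)\ge\tfrac12c_0\,\delta_1^{-\alpha-1},
\]
provided $\eta$ is fixed small enough and $\delta_1\le\delta_0$, for a suitable $\delta_0>0$. If a function has derivative at least $A>0$ on an interval of length $\ell$, the integral of its square is at least $A^2\ell^3/12$. Applying this to $\ip{y'}e$, we obtain
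\begin{equation}\label{cost}
\int_{\tau_1}^{\tau_1+\ell}\|y'\|^2\ge c\,\delta_1^{-\alpha}\ell=c\,\eta\,\delta_1^{1-\alpha/2}\qquad\text{whenever }\delta_1\le\delta_0 .
\end{equation}

Suppose that $\delta_1\le\delta_0$. Put $\delta_n=\delta(y(\tau_n))$ and define $\tau_{n+1}=\tau_n+\eta\delta_n^{1+\alpha/2}$, for as long as $\delta_n\le\delta_0$. If the process never stops, then $\tau_n\to\infty$, because $\delta(y)$ is positive and continuous. Summing \eqref{cost} then contradicts \eqref{two}$_1$. Hence $\delta_n\le\delta_0<\delta_{n+1}\le2\delta_n$ for some $n$, and \eqref{cost} gives
\[
\int_{\tau_1}^\infty\|y'\|^2\ge c\,\eta\,(\delta_0/2)^{1-\alpha/2}.
\]
This is false for large $\tau_1$. Consequently $\delta(y)>\delta_0$ for all large $\tau$, and $y'$ is bounded by \eqref{two}$_2$.

\subsection{The case $\alpha=0$}

Since all $c_{ij}$ are positive, $W$ is bounded below and its sublevel sets are compact subsets of $\Oo$. By \eqref{energy},
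\begin{equation}\label{Elog}
E'\ge(\tau-\tfrac12)\|y'\|^2-\tfrac12\|g\|^2,
\end{equation}
so $E$ again has a limit in $(-\infty,+\infty]$. Suppose that $E\to+\infty$. For large $\tau$ we then have $\|y'\|^2=2E+2W\ge\frac32E$, and so $E'\ge\frac54\tau E$. It follows that $\rho\|y'\|^2\ge c\,e^{\tau^2/8}$.

On the other hand, $y'=\tau y-\dot\xi$ and $dt=-\rho\,d\tau$. By Lemma \ref{sund}, $\rho\|y\|^2=I/\rho\le C/\tau$, and therefore
\[
\int_{\tau_0}^\tau\rho\|y'\|^2\le C\tau^2+2\int_0^{t_0}\|\dot\xi\|^2dt\le C\tau^2 .
\]
This is a contradiction. Thus $E$ has a finite limit and, by \eqref{Elog}, $\int^\infty\|y'\|^2<\infty$.

At all times when $\|y'\|\le1$, the quantity $W(y)=\frac12\|y'\|^2-E$ is bounded. At these times $y$ lies in a fixed compact subset of $\Oo$, and $|(W(y))'|\le C$. So it is enough to show that $\|y'\|\le1$ for large $\tau$. If not, there are arbitrarily late intervals on which $\|y'\|$ passes from $\frac12$ to $1$ while staying between these values. Across such an interval $W(y)$ increases by $\frac38+o(1)$, so its length is bounded below. This contradicts the integrability of $\|y'\|^2$.

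\subsection{The case $\alpha>2$}

We use a blow-up argument, with the choice of points made as in \cite{PQS}. Let $r(t)=\min_{i<j}r_{ij}(t)$ and $L=r^{1/\beta}=r^{1+\alpha/2}$. We claim that
\begin{equation}\label{typeI}
L(t)\ge ct .
\end{equation}

If this fails, for every $n$ there is $s_0$, tending to zero as $n\to\infty$, with $L(s_0)<s_0/(4n)$. Given $s_j$, choose, if possible, $s_{j+1}$ with $|s_{j+1}-s_j|\le nL(s_j)$ and $L(s_{j+1})<L(s_j)/2$. All the intervals involved lie in $[s_0/2,3s_0/2]$, where $L$ has a positive minimum. The process therefore ends, at a time $t_n$ such that
\[
L(t)\ge\tfrac12L(t_n)\quad\text{for }|t-t_n|\le nL(t_n).
\]
Moreover $t_n\to0$, and so $r(t_n)\to0$. The functions
\[
X^n(s)=r(t_n)^{-1}\,x\big(t_n+L(t_n)s\big),\qquad |s|\le n,
\]
solve \eqref{newton}. Their mutual distances are at least $2^{-\beta}$, and the least one equals $1$ at $s=0$. Their total energy is $r(t_n)^\alpha$ times that of $x$, and tends to zero. In particular, their velocities are uniformly bounded.

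Pass to a subsequence along which all mutual distances at $s=0$ converge in $[1,\infty]$. Put two bodies in the same group if the limit is finite. Distances between different groups tend to infinity, locally uniformly in $s$. After a translation and a further extraction, each group converges in $C^2_{\rm loc}(\R)$ to a collision-free solution of its own equations of motion, defined on all of $\R$. The energies of these solutions add up to zero, and at least one group has two or more bodies.

Consider such a group $S$ in its center of mass frame. Let $I_S$, $K_S$ and $h_S$ be its moment of inertia, kinetic energy and total energy. Then
\[
\frac{d^2I_S}{ds^2}=2\alpha h_S-(2\alpha-4)K_S .
\]
If $h_S\le0$, then $I_S$ is concave and nonnegative on $\R$, hence constant. This forces $K_S\equiv0$, so the group rests at a critical point of $U_S$, contrary to (H). Therefore $h_S>0$. The kinetic energies of the centers of mass are nonnegative, so the energies of the groups have a positive sum. This contradiction proves \eqref{typeI}.

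By \eqref{typeI}, $r\ge ct^\beta$. Conservation of energy gives $\|\dot x\|\le Ct^{-\alpha\beta/2}=Ct^{\beta-1}$, and hence $\|\xi\|\le Ct^\beta$. In view of \eqref{var1}, these three bounds complete the proof of Proposition \ref{compact}. \hfill$\square$

\section{Long time behavior of the rescaled motion}\label{long}

To treat collisions and escapes together, in the next two lemmas we let $W$ be any real analytic function on an open subset $\Oo$ of a Euclidean space. We consider a solution of $y''=\Gamma y'+\nabla W(y)+g$ on $[\tau_0,\infty)$, $\tau_0\ge1$, such that
\begin{equation}\label{hyp}
\begin{array}{l}
\text{$y$ remains in a compact subset of $\Oo$, and $y'$ is bounded;}\\[2pt]
\text{$\Gamma$ is a nonzero constant, or $\Gamma=\tau$;}\\[2pt]
\text{$\|g(\tau)\|\le C\tau^{-p}$ for some $p>1$.}
\end{array}
\end{equation}
We write $\sigma$ for the sign of $\Gamma$ and put $\gamma=|\Gamma|$. Thus $\gamma\ge c>0$ and $|\Gamma'|\le1$.

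\begin{Def}
The \emph{$\Omega$-limit set} $\Omega(y)$ consists of all limits of sequences $y(\tau_n)$ with $\tau_n\to\infty$.
\end{Def}

The following is the counterpart of \cite[Lemmas 7 and 8]{GMN}.

\begin{lemm}\label{omega}
Assume \eqref{hyp}. Then:
\begin{itemize}
\item[{\rm(i)}] $\Omega(y)$ is a nonempty, compact, connected subset of $\Oo$, and the distance from $y(\tau)$ to it tends to zero;
\item[{\rm(ii)}] $y'(\tau)\to0$, and $W$ has a constant value $W_\infty$ on $\Omega(y)$;
\item[{\rm(iii)}] if $\Gamma$ is constant, $\Omega(y)$ consists of critical points of $W$.
\end{itemize}
\end{lemm}

\begin{proof}
Property (i) holds for every continuous curve with relatively compact range. By \eqref{energy}, $\sigma E'\ge\frac12\gamma\|y'\|^2-C\|g\|^2$. Since $E$ is bounded, $\gamma\|y'\|^2$ is integrable and $E$ converges. The function $\|y'\|^2=2E+2W(y)$ is then integrable and uniformly continuous, so it tends to zero. Hence $W(y)$ converges, which proves (ii).

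If $y(\tau_n)\to a$, then $y(\tau_n+\cdot)\to a$ uniformly on $[0,1]$, by (ii). For constant $\Gamma$, we integrate the equation over $[\tau_n,\tau_n+1]$ and let $n\to\infty$. This gives $\nabla W(a)=0$.
\end{proof}

\begin{lemm}\label{single}
Assume \eqref{hyp}. Then $\int_{\tau_0}^\infty\|y'\|<\infty$, and $\Omega(y)$ is a single point $a$, with $\nabla W(a)=0$. If $\Gamma$ is constant, then $\|y(\tau)-a\|\le C\tau^{-\nu}$ for some $\nu>0$.
\end{lemm}

\begin{proof}
Put $F=\nabla W(y)$ and, for $\varepsilon>0$,
\[
H=E+\frac\varepsilon\Gamma\ip F{y'},\qquad \mathcal D=\gamma\|y'\|^2+\frac1\gamma\|F\|^2 .
\]
Differentiation gives
\[
H'=\Gamma\|y'\|^2+\ip g{y'}+\frac\varepsilon\Gamma\Big(\|F\|^2+\ip{\nabla^2W(y)y'}{y'}+\ip Fg\Big)
+\varepsilon\Big(1-\frac{\Gamma'}{\Gamma^2}\Big)\ip F{y'} .
\]
The Hessian is bounded along the trajectory. By Young's inequality,
\[
\sigma H'\ge\big(\tfrac34-C\varepsilon\big)\gamma\|y'\|^2+\frac\varepsilon{2\gamma}\|F\|^2-C\|g\|^2,
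\]
with $C$ independent of $\varepsilon\le1$. We fix $\varepsilon$ so small that
\begin{equation}\label{lyap}
\sigma H'\ge c\,\mathcal D-C\tau^{-2p}.
\end{equation}
By Lemma \ref{omega}(ii), $H\to-W_\infty$. Integrating \eqref{lyap} over $(\tau,\infty)$, we obtain
\begin{equation}\label{Phi}
0<\Phi(\tau):=\int_\tau^\infty\big(\mathcal D(s)+s^{-2p}\big)\,ds
\le C\big(\|y'\|^2+\|F\|^2+|W(y)-W_\infty|+\tau^{1-2p}\big).
\end{equation}

Cover $\Omega(y)$ by finitely many neighborhoods furnished by Lemma \ref{loj}. By Lemma \ref{omega}(i)--(ii), for all small $\theta>0$ and large $\tau$,
\[
|W(y)-W_\infty|^{1-\theta}\le C\|F\| .
\]
We take $\theta<\frac12$ so small that also $(2p-1)(1-\theta)\ge p$, which is possible because $p>1$. The function $\Sigma:=\|y'\|+\|F\|+\tau^{-p}$ is bounded. Therefore \eqref{Phi} implies
\begin{equation}\label{key}
\Phi^{1-\theta}\le C\,\Sigma\qquad\text{for large }\tau .
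\end{equation}
On the other hand, $\mathcal D\ge c\|y'\|^2$ and $\mathcal D\ge2\|y'\|\|F\|$, so that $-\Phi'=\mathcal D+\tau^{-2p}\ge c\|y'\|\Sigma$. Together with \eqref{key}, this gives $-(\Phi^\theta)'\ge c\|y'\|$, and hence
\begin{equation}\label{length}
\int_\tau^\infty\|y'\|\le C\,\Phi(\tau)^\theta .
\end{equation}
Thus $y$ converges to a point $a$.

If $\Gamma$ is constant, $a$ is critical by Lemma \ref{omega}(iii). If $\Gamma=\tau$, it is critical because $\|F\|^2/\tau$ is integrable. Finally, for constant $\Gamma$ we have $-\Phi'\ge c\Sigma^2\ge c\,\Phi^{2-2\theta}$. Hence $\Phi\le C\tau^{-1/(1-2\theta)}$, and \eqref{length} gives the stated rate with $\nu=\theta/(1-2\theta)$.
\end{proof}

We can now state our principal result. Recall that $\rho=t^{2/(2+\alpha)}$ if $\alpha>0$, and $\rho\sim t\sqrt{2|\log t|}$ if $\alpha=0$.

\begin{theo}\label{main}
Let $N\ge2$, $d\ge1$, $\alpha\ge0$, $\alpha\ne2$, and assume {\rm(H)}, as is always true in the gravitational case. For every collision solution there is a solution $a\in\Oo$ of \eqref{cc} such that, as $t\downarrow0$,
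\begin{equation}\label{asym}
x(t)=x_*+\rho(t)\big(a+o(1)\big),\qquad \dot x(t)=\dot\rho(t)\big(a+o(1)\big).
\end{equation}
If $\alpha>0$, the first remainder is $O(|\log t|^{-\nu})$ for some $\nu>0$. Moreover, the normalized configuration of each colliding group describes a curve of finite length, and so does the unit vector $(x_i-x_j)/r_{ij}$ for any two bodies of the group. In particular, the shape converges and there is no infinite spin.
\end{theo}

\begin{proof}
By \eqref{coef} and Proposition \ref{compact}, the conditions \eqref{hyp} hold. By Lemmas \ref{omega} and \ref{single}, $y$ has finite length and $(y,y')\to(a,0)$, where $a$ solves \eqref{cc}. Now $z-x_*=O(t)$ and $\dot z=O(1)$, while $t/\rho\to0$ and $\dot\rho\to\infty$. Hence \eqref{asym} and the rate follow from \eqref{var1}, \eqref{var2} and Lemma \ref{single}. The normalized configurations and the unit vectors are smooth functions of $y\in\Oo$. Since $y$ stays in a compact subset of $\Oo$, they also have finite length.
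\end{proof}

By Remark \ref{cotes}, the value $\alpha=2$ must be excluded.

We turn to escapes. In the rest of this section $t$ is the physical time and tends to $+\infty$.

\begin{theo}\label{escape}
Consider the gravitational case with $0<\alpha<2$, and a solution defined for all large $t$. Let a set $S$ of bodies be divided into $n\ge2$ clusters, with masses $M_l$ and centers of mass $z_l$. Let $\bar z$ be the center of mass of $S$. Suppose that, for some $q>\frac12$ and all large $t$,
\begin{itemize}
\item[{\rm(a)}] $ct^\beta\le|z_l-z_m|\le Ct^\beta$ for $l\ne m$;
\item[{\rm(b)}] each cluster has diameter at most $Ct^\beta(\log t)^{-q}$;
\item[{\rm(c)}] each body outside $S$ is at distance at least $ct^\beta(\log t)^q$ from $\bar z$.
\end{itemize}
Then $t^{-\beta}(z_l-\bar z)_{l=1}^n$ converges, along a curve of finite length, to a central configuration of the masses $M_1,\dots,M_n$.
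\end{theo}

\begin{proof}
Let $\tau=\log t$ and $K(v)=\alpha v/|v|^{\alpha+2}$. Then $M_l\ddot z_l=\sum m_im_jK(x_j-x_i)$, where $i$ runs over the $l$-th cluster and $j$ over its complement.

If $j$ belongs to the $m$-th cluster, we expand $K$ at $z_m-z_l$. The first order terms cancel in the sum, by the definition of center of mass. Since $\beta(\alpha+2)=2$, the remainder is $O(t^{-\beta(\alpha+3)}t^{2\beta}\tau^{-2q})=O(t^{\beta-2}\tau^{-2q})$. If $j\notin S$, then
\[
K(x_j-x_i)=K(x_j-\bar z)+O\big(t^{\beta-2}\tau^{-q(\alpha+2)}\big).
\]
The first term gives all the clusters the same acceleration, and drops out of $\ddot z_l-\ddot{\bar z}$.

Consequently, $\xi=(z_l-\bar z)_l$ satisfies $\ddot\xi=\nabla\tilde U(\xi)+O(t^{\beta-2}\tau^{-2q})$, where the potential $\tilde U$ and the scalar product are those of the masses $M_l$. For $y=t^{-\beta}\xi$ this becomes
\[
y''=-\kappa y'+\nabla W(y)+O(\tau^{-2q}),\qquad W=\tilde U+\tfrac12\beta(1-\beta)\|y\|^2 .
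\]
By (a), $y$ stays in a compact set free of collisions. Thus $y''+\kappa y'$ is bounded and, since $\kappa>0$, so is $y'$. Lemma \ref{single} applies with $\Gamma=-\kappa$ and $p=2q$.
\end{proof}

\begin{coro}
In the Newtonian problem, suppose that all mutual distances tend to infinity as $t\to\infty$. Then there are $v,b\in\R^{dN}$ such that
\[
x(t)=v\,t+b\,t^{2/3}+o(t^{2/3}).
\]
On each maximal set of two or more bodies with the same $v_i$, the vector $b$ is a central configuration.
\end{coro}

\begin{proof}
Marchal and Saari \cite{MS} proved that such a motion satisfies $x=vt+O(t^{2/3})$ for some $v$, and that $ct^{2/3}\le r_{ij}\le Ct^{2/3}$ for large $t$ whenever $v_i=v_j$, $i\neq j$. Let $S$ be a maximal set of bodies with the same $v_i$. Its center of mass satisfies $\ddot{\bar z}=O(t^{-2})$, so that $\bar z=v_it+O(\log t)$. If $|S|\ge2$, we apply Theorem \ref{escape} with clusters consisting of one body each.
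\end{proof}

\section{Dimension of the set of collision orbits}\label{size}

Let $0<\alpha<2$. We denote by $\mathcal C_\Pp\subset\R^{2dN}$ the set of all states $(x(t),\dot x(t))$ of collision solutions of type $\Pp$. Up to reversal of the velocities, these are the initial data leading to such a collision. The \emph{index} of a solution $a$ of \eqref{cc} is the number of negative eigenvalues of $\nabla^2W(a)$ on $Y$. We write $\mathcal H^s$ for Hausdorff outer measure.

By \eqref{split} and \eqref{resc}, the vector $Z=(y,y',z,\dot z)\in Y^2\times\Delta^2$ satisfies
\begin{equation}\label{Z}
Z'=\mathcal F(Z,\tau)=\big(y',\,\kappa y'+\nabla W(y),\,0,\,0\big)+O(e^{-\tau}).
\end{equation}
By Theorem \ref{main}, along each collision solution $Z$ converges to a point $Z_*=(a,0,x_*,\dot z(0+))$. Near such a point the remainder in \eqref{Z} is $O(e^{-\tau})$ together with its derivative in $Z$.

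For an integer $n$, the value $Z(n)$ is an invertible linear function of the state at time $t=e^{-n}$. Let $\varphi^n_s$ be the flow of \eqref{newton} over the time $se^{-n}$, written in these linear coordinates. By \eqref{var1}, its generator is
\[
V_n(Z)=\big(\beta y-y',\ \beta(\beta y-y')-\nabla U_0(y),\ 0,\ 0\big)+O(e^{-n}).
\]
By \eqref{cc}, $V_n(Z)\to e_*:=\beta(a,a,0,0)$ as $Z\to Z_*$ and $n\to\infty$.

Fix $Z_*$, and let $A$ be the derivative at $Z_*$ of the principal part of \eqref{Z}. Let $P$ be the spectral projection for the eigenvalues of $A$ with positive real part, and let $Q=1-P$. Each eigenvalue $\mu$ of $\nabla^2W(a)$ produces the two roots of $\zeta^2-\kappa\zeta-\mu=0$. Since $\kappa>0$, both have positive real part if $\mu<0$, and exactly one has if $\mu\ge0$. Therefore
\begin{equation}\label{rank}
\operatorname{rank}Q=2dk+d(N-k)-\operatorname{index}a=d(N+k)-\operatorname{index}a .
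\end{equation}
By homogeneity, $\nabla^2W(a)a=(\alpha+2)\lambda a=(1-\kappa)a$. Hence $Ae_*=e_*$, and $Pe_*=e_*$.

Choose $b\in(0,\frac14]$ so that $3b$ is smaller than all positive real parts of eigenvalues of $A$. There is a scalar product $(\cdot,\cdot)$, with norm $|\cdot|$, for which $P$ is orthogonal and
\[
(Av,v)\ge3b|v|^2\quad\text{if }Pv=v,\qquad (Av,v)\le b|v|^2\quad\text{if }Qv=v .
\]
Finally, choose a small open ball $B$ centered at $Z_*$, and an integer $n_B$, such that
\begin{equation}\label{ball}
|\partial_Z\mathcal F(Z,\tau)-A|\le b,\qquad |V_n(Z)-e_*|\le\tfrac14|e_*|\qquad\text{for }Z\in\overline B,\ \ \tau,n\ge n_B .
\end{equation}
For $n\ge n_B$, let $\mathcal M(B,n)$ be the set of values $Z(n)$ of those collision solutions of type $\Pp$ that satisfy $Z(\tau)\in B$ for all $\tau\ge n$. The next lemma is an instance of the cone argument of stable manifold theory.

\begin{lemm}\label{cone}
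If $Z,\tilde Z\in\mathcal M(B,n)$, then $|P(Z-\tilde Z)|\le|Q(Z-\tilde Z)|$. Thus $\mathcal M(B,n)$ is a Lipschitz graph over a subset of the range of $Q$. Moreover, the collision point $x(0+)$ is a Lipschitz function on $\mathcal M(B,n)$.
\end{lemm}

\begin{proof}
Let $D(\tau)$ be the difference of the two trajectories. It is bounded, and $|D'-AD|\le b|D|$ by \eqref{ball}. The function $\psi=|PD|^2-|QD|^2$ therefore satisfies
\[
\tfrac12\psi'\ge3b|PD|^2-b|QD|^2-b|D|^2=2b\,\psi .
\]
Since $\psi$ is bounded, $\psi\le0$ for all $\tau\ge n$. This proves the first assertion.

It follows that $|D|\le\sqrt2|QD|$ and $\frac12(|QD|^2)'\le3b|QD|^2$. Hence $|D(\tau)|\le\sqrt2\,e^{3b(\tau-n)}|D(n)|$. Since $x(0+)=z|_{\tau=n}-\int_n^\infty e^{-\tau}\dot z\,d\tau$ and $3b<1$, the last assertion follows.
\end{proof}

For the lower bound we shall use the theorem of Marchal \cite{Ma,Che}, in the form proved in \cite{FT}. In the gravitational case with $d\ge2$ and $0<\alpha<2$, the action $\int_0^1(\frac12\|\dot x\|^2+U(x))\,dt$ has a minimizer among the paths joining any two given configurations, which may contain collisions. Every minimizer is free of collisions on $(0,1)$ and solves \eqref{newton} there.

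\begin{theo}\label{dimension}
Let $0<\alpha<2$, assume {\rm(H)}, and let $\Pp$ have $k<N$ blocks.
\begin{itemize}
\item[{\rm(i)}] For $0\le j\le d(N-k)$, the states in $\mathcal C_\Pp$ whose limit $a$ has index at least $j$ are covered by countably many Lipschitz images of subsets of $\R^{d(N+k)+1-j}$.
\item[{\rm(ii)}] In the gravitational case with $d\ge2$, the measure $\mathcal H^{d(N+k)+1}$ is positive and $\sigma$-finite on $\mathcal C_\Pp$. Thus $\mathcal C_\Pp$ has Hausdorff codimension exactly $d(N-k)-1$, and the set of all data leading to a collision has codimension exactly $d-1$.
\end{itemize}
\end{theo}

\begin{proof}
(i) Consider the limit points $Z_*$ of index at least $j$. By Lindel\"of's theorem, countably many of the associated balls $B$ cover them all. A trajectory converging to one of these points eventually remains in one of these balls. Each state under consideration is therefore of the form $\varphi^n_s(Z)$ with $Z\in\mathcal M(B,n)$, for one of countably many pairs $(B,n)$. The flow is locally Lipschitz on its open domain. The claim now follows from Lemma \ref{cone} and \eqref{rank}.

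(ii) Put $m=d(N+k)$, and use the countable family obtained in (i) for $j=0$. We only have to show that $\mathcal H^{m+1}(\mathcal C_\Pp)>0$.

By Marchal's theorem, every pair formed by a configuration of type $\Pp$ and a collision-free configuration equals $(x(0+),x(1))$ for some collision solution. These pairs fill an open subset of the $m$-dimensional space $\Delta\times\R^{dN}$. By Lemma \ref{cone}, the map $Z\mapsto(x(0+),x(1))$ is locally Lipschitz on the part of $\mathcal M(B,n)$ where it is defined. Hence $\mathcal H^m(\mathcal M(B,n))>0$ for some $(B,n)$. We choose a compact set $B'\subset B$ such that $\mathcal M:=\mathcal M(B,n)\cap B'$ still has positive measure. By Lemma \ref{cone} and \eqref{rank}, $\operatorname{rank}Q=m$ and $\mathcal H^m(Q\mathcal M)>0$.

Write $\varphi_s=\varphi^n_s$, and take $s_0\in(0,\frac12)$ with $\varphi_s(B')\subset B$ for $|s|\le2s_0$. Let $Z,\tilde Z\in\mathcal M$, $D=Z-\tilde Z$ and $|s|\le2s_0$. By \eqref{ball},
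\[
|\varphi_s(Z)-\tilde Z-(D+se_*)|\le\tfrac14|s||e_*| .
\]
By Lemma \ref{cone} and $Pe_*=e_*$,
\[
\sqrt2\,|D+se_*|\ge|QD|+|PD+se_*|\ge|s||e_*| .
\]
These two inequalities give $|s|+|D|\le C|\varphi_s(Z)-\tilde Z|$. For $|s|,|\tilde s|\le s_0$, Gronwall's lemma then yields
\[
|s-\tilde s|+|Z-\tilde Z|\le C|\varphi_{s-\tilde s}(Z)-\tilde Z|\le C|\varphi_s(Z)-\varphi_{\tilde s}(\tilde Z)| .
\]
The points $\varphi_s(Z)$ with $Z\in\mathcal M$ and $|s|\le s_0$ represent states in $\mathcal C_\Pp$. We have shown that $\varphi_s(Z)\mapsto(QZ,s)$ is a well-defined Lipschitz map from the set of these points onto $Q\mathcal M\times[-s_0,s_0]$. The latter set has positive $(m+1)$-dimensional outer measure, by Fubini's theorem. Hence $\mathcal H^{m+1}(\mathcal C_\Pp)>0$.

Finally, the largest dimension occurs for $k=N-1$, which gives codimension $d-1$.
\end{proof}

\end{document}
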